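# The Nash–Kuiper theorem for surfaces beyond the exponent 1/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $\alpha>1/3$ such that every short immersion (embedding) of a compact Riemannian surface in $\mathbb R^3$ is a uniform limit of $C^{1,\alpha}$ isometric immersions (embeddings). Hence the Onsager exponent $1/3$ is not the threshold between flexibility and rigidity. We obtain the same conclusion for the two-dimensional Monge–Ampère equation.

## 1. Introduction

Write $du^2$ for the metric induced by a map $u:(\Sigma,g)\to\mathbb R^3$. The map is *short* if $du^2\le g$ and *isometric* if $du^2=g$. The Nash–Kuiper theorem [12, 15] states that a short $C^1$ immersion (embedding) of a compact smooth Riemannian surface is a uniform limit of $C^1$ isometric immersions (embeddings). By Borisov's rigidity theorem [2, 6], this fails in $C^{1,\alpha}$ for $\alpha>2/3$. The critical exponent is unknown.

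**Previous results.** The approximation theorem was known in $C^{1,\alpha}$ in the following ranges.

- For $\alpha<1/7$ on discs, by Borisov and by Conti, De Lellis and Székelyhidi [6].
- For $\alpha<1/5$ on discs, by De Lellis, Inauen and Székelyhidi [8], and on compact surfaces, by Cao and Székelyhidi [5].
- For $\alpha<1/3$ on discs, by Cao, Hirsch and Inauen [4], who also indicate the extension to compact surfaces.

The last range is the best known; see the tables in [11]. Inauen's later improvement [10] concerns dimensions at least three. For very weak solutions of the Monge–Ampère equation, introduced into this theory by Lewicka and Pakzad [14], the record is also $\alpha<1/3$ [3].

Two values have been proposed for the threshold. One is $1/3$, by analogy with Onsager's conjecture [4, 10]. The other is $1/2$ [7, 9]. We rule out the first.

**Theorem A.** *There is an absolute constant $\alpha\in(1/3,1/2)$ with the following property. Let $\Sigma$ be a compact smooth surface, with or without boundary, and let $g$ be a metric of class $C^{0,2\alpha}$, for instance a smooth one. Then every short $C^1$ immersion $u:\Sigma\to\mathbb R^3$ is a uniform limit of $C^{1,\alpha}$ isometric immersions. If $u$ is an embedding, these can be chosen to be embeddings.*

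In particular, the round unit sphere has $C^{1,\alpha}$ isometric embeddings into arbitrarily small balls.

**Theorem B.** *There is an absolute constant $\alpha'>1/3$ with the following property. Let $\Omega\subset\mathbb R^2$ be bounded and open, and let $f\in L^\infty(\Omega)$. Then the functions $v\in C^{1,\alpha'}(\mathbb R^2)$ satisfying*
$$-\tfrac12\operatorname{curl}\operatorname{curl}(\nabla v\otimes\nabla v)=f\quad\text{in }\mathcal D'(\Omega)$$
*are dense in $C^0(\overline\Omega)$.*

The gain over $1/3$ is small, and we do not compute it. Whether the threshold is $1/2$ remains open.

**The idea.** A corrugation of frequency $N$ creates second derivatives of size $N$ and a metric error of size $1/N$. The exponent $1/3$ expresses the fact that their product is of order one. Modulo symmetric gradients, however, the leading error involves only one component of the second fundamental form: the component along the crests.

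The key idea of Lewicka's $C^{1,1-}$ theorem in $\mathbb R^4$ [13] is to arrange the earlier corrugations so that this component is small. She uses the second normal direction for that purpose. We achieve it with one normal. We first add parabolic pleats that make the surface saddle-shaped, and then corrugate along an *asymptotic direction* of each pleat. The result resembles the Kresling pattern of a twisted paper cylinder. At the edges of the pleats we use a logarithmic cutoff and a period-doubling cascade like that of [1].

This makes the product of error and second derivative an arbitrarily small constant (Proposition 4). To turn a constant gain into a better exponent, all other steps must lose only absolute constants. We therefore replace the approximate integration by parts of [4, 13] by an exact reduction (Lemma 1), and iterate with a fixed ratio.

## 2. The model operator and an exact reduction

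Products of 1-forms are symmetric products, and $|\cdot|$ is the operator norm. The letter $C$ denotes absolute constants. A family of smooth fields on $\mathbb R^2$ is *bounded* if it is bounded in $C^j(\mathbb R^2)$ for every $j$. Put
$$\|F\|_\varepsilon=\sum_{j=0}^2\varepsilon^j\sup|\nabla^jF|.$$

For a symmetric tensor field $H$, a function $\varphi$ and a 1-form $w$, set
$$(Sw)_{ij}=\partial_iw_j+\partial_jw_i,\qquad Q_H(\varphi,w)=Sw+d\varphi^2-2\varphi H .$$
This is the leading change of metric under a normal displacement $\varphi$ and a tangential displacement $w$ of a surface with second fundamental form $H$; compare [11]. It is covariant under linear changes of coordinates. Direct expansion gives
$$Q_H(\varphi+\varphi',\,w+w'-\varphi'd\varphi)=Q_H(\varphi,w)+Q_{H+\nabla^2\varphi}(\varphi',w').\tag{1}$$
We call the pair on the left the *superposition* of $(\varphi,w)$ and $(\varphi',w')$.

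**Lemma 1.** *There are absolute constants $r_0\in(0,1)$ and $C_0\ge1$ with the following property. Let $\rho,\varepsilon>0$ and $i\in\{1,2\}$. Let $H,D$ be smooth symmetric tensor fields on $\mathbb R^2$ with*
$$\|D-\rho I\|_\varepsilon\le r_0\rho,\qquad \|H\|_\varepsilon\le r_0\rho^{1/2}/\varepsilon .$$
*Then there are smooth $\varphi,w,b$ with*
$$Q_H(\varphi,w)=D-\rho\,b\,dx_i^2,\qquad \tfrac12\le b\le\tfrac32,$$
$$|\varphi|\le C_0\rho^{1/2}\varepsilon,\qquad|\nabla^2\varphi|\le C_0\rho^{1/2}/\varepsilon .$$
*For fixed $\rho$ and $\varepsilon$, a bounded family of $(H,D)$ gives a bounded family of $(\varphi,w,b)$.*

*Proof.* By symmetry take $i=1$. The substitution $\varphi=\rho^{1/2}\varepsilon\hat\varphi(x/\varepsilon)$, $w=\rho\varepsilon\hat w(x/\varepsilon)$ reduces the problem to $\rho=\varepsilon=1$.

Let $F_0(t)$ be $e^{\mathrm it}$ times a nonzero real function in $C_c^\infty(0,\frac14)$. Let $F$ be the positive multiple of
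$$\sum_{j=0}^3c_jF_0(t-j/4),\qquad(c_0,\dots,c_3)=(1,\mathrm i,\mathrm i,1),$$
for which $\int|F'|^2=2$. Since $\sum c_j^2=\sum jc_j^2=0$, we have $\int F'^2=\int tF'^2=0$. Put $f_\theta=\operatorname{Re}(e^{\mathrm i\theta}F)\in C_c^\infty(0,1)$. Then $\int tf_\theta'^2$ is independent of $\theta$, and
$$\int f_\theta'^2=1,\qquad\int f_\theta f_\theta'=0,\qquad\int(\partial_\theta f_\theta)f_\theta'=\tfrac12\operatorname{Im}\int\bar FF'=:k>0.\tag{2}$$

Work on a strip $n\le x_2\le n+1$, with $n\in\mathbb Z$ and $t=x_2-n$. Define the following functions of $(x_1,\theta)$ or $(x_1,\theta,t)$:
$$\mu=\int_0^1H_{22}f_\theta\,dt,\qquad A=\mu+\Big(\mu^2+\int_0^1D_{22}\,dt\Big)^{1/2},\qquad\Phi=Af_\theta,$$
$$W=\frac12\int_0^t\big(D_{22}+2\Phi H_{22}-(\partial_t\Phi)^2\big),\qquad J=\int_0^1W\,dt .$$
The choice of $A$ gives $W=0$ at $t=1$. When $H=0$ and $D=I$, we have $A=1$ and $J$ is constant. So in general $A$ and $J$ are within $O(r_0)$ of these constants in $C^2$.

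For small $r_0$, we can therefore solve the ordinary differential equation
$$(kA^2+\partial_\theta J)\,\Theta'=\int_0^1(D_{12}+2\Phi H_{12})\,dt-\partial_{x_1}J,\qquad\Theta(0)=0,\tag{3}$$
whose coefficients are evaluated at $\theta=\Theta(x_1)$. The coefficients are bounded and periodic in $\theta$, so the solution is global. Moreover $\Theta'$ and $\Theta''$ are $O(r_0)$. Set
$$\varphi=\Phi|_{\theta=\Theta},\qquad w_2=W|_{\theta=\Theta},\qquad w_1=\int_0^t\big(D_{12}+2\varphi H_{12}-\partial_1\varphi\,\partial_2\varphi-\partial_1w_2\big).$$

By (2), $\int_0^1\partial_1\varphi\,\partial_2\varphi\,dt=kA^2\Theta'$. Thus (3) says exactly that $w_1=0$ at $t=1$. So $w$ vanishes on the edges of each strip, and $\varphi$ vanishes near them. The pieces fit together smoothly, because $w_2$ and then $w_1$ are $x_2$-primitives of globally smooth functions.

By construction, the $22$ and $12$ components of $Q_H(\varphi,w)$ equal those of $D$. The first two $x_1$-derivatives of $\varphi$, $\partial_2\varphi$ and $w_2$ are $O(r_0)$. Hence $\partial_1w_1=O(r_0)$, and
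$$b:=D_{11}-2\partial_1w_1-(\partial_1\varphi)^2+2\varphi H_{11}=1+O(r_0).$$
The bounds on $\varphi$ follow from its formula. Differentiating (3) and the formulas above bounds all higher derivatives in terms of those of $H$ and $D$, uniformly in $n$. ∎

## 3. Pleats

Let $\langle\cdot\rangle$ denote the mean over $\theta\in\mathbb R/2\pi\mathbb Z$.

**Lemma 2.** *For each $\tau\in(0,\frac12)$ there are a nonnegative $Y\in C_c^\infty(0,1)$ and a smooth function $Z(s,\theta)$, odd and $2\pi$-periodic in $\theta$ and zero for $s\notin\operatorname{supp}Y$, such that*
$$\int 2Y\ge\tfrac1{12},\qquad\langle Z_\theta^2\rangle=2Y,\qquad|Z_{\theta\theta}|\le C,\qquad|Z\,(1+Y'')|\le C\tau .$$

*Proof.* Fix a smooth $\chi_0:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Put
$$d=\min(s,1-s),\qquad\chi=\chi_0(\tau\log d),\qquad Y=\chi^2\,s(1-s)/2 .$$
Then $\sqrt Y$ is smooth. We have $\chi=1$ where $d\ge e^{-1/\tau}$, and in particular on $[\frac14,\frac34]$. This gives the integral bound. Also $d^j|(\chi^2)^{(j)}|\le C\tau$ for $j=1,2$, so $|1+Y''|\le1-\chi^2+C\tau/d$. Since $Y\le d$,
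$$Y|1+Y''|\le e^{-1/\tau}+C\tau\le C\tau.\tag{4}$$

Choose $n$ with $4^{-n}\sup|1+Y''|\le\tau$. Take smooth functions $p_0,\dots,p_n$ on $[0,1]$ with $\sum p_j^2=1$, where $p_j$ is supported in $[2^{-j-1},2^{1-j}]$ for $j<n$ and $p_n$ is supported in $[0,2^{1-n}]$. Set
$$Z=2\sqrt Y\sum_{j=0}^n2^{-j}p_j(\sqrt Y)\sin(2^j\theta).$$
Orthogonality gives $\langle Z_\theta^2\rangle=2Y$. At most three terms are nonzero at each $s$. The support conditions then give $|Z_{\theta\theta}|\le C$ and $|Z|\le C(Y+4^{-n})$. Now use (4). ∎

**Lemma 3.** *Let $M\ge1$ and $\gamma\in(0,1)$. There is $\Gamma\ge1$ such that, for all large $N$, there are pairs $(\varphi,w)$ on the $(s,t)$-plane with the following properties. They have periods $3$ in $s$ and $2\pi/N$ in $t$, and depend smoothly on $(s,t)$ and on parameters $(b,m)\in[\frac14,2]\times[-M,M]$. With $E=Q_{m\,dt^2}(\varphi,w)-b\,ds^2$,*
$$|\nabla^2\varphi|\le\Gamma N,\qquad|E|\le\frac{\gamma}{\Gamma N}.\tag{5}$$
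*Moreover, for $j=1,2$ and uniformly in the parameters,*
$$|\nabla^{2+j}\varphi|=O(N^{1+j}),\qquad|\nabla^jE|=O(N^{j-1})\qquad(N\to\infty).\tag{6}$$

*Proof.* We will choose $m_0>0$, then $\Gamma$, then $\tau$. Take $Y,Z$ from Lemma 2, and put
$$J=\int(Y'^2+2Y)\ge\tfrac1{12},\qquad c=\Big(\frac{3b}{2J(m^2+m_0^2)}\Big)^{1/4},\qquad a=\Big(\frac{3b\,m_0^2}{m^2+m_0^2}\Big)^{1/2}.$$
Then
$$2c^4m^2J+a^2=3b,\qquad c\le Cm_0^{-1/2},\qquad a\le3,\qquad|am|\le3m_0.\tag{7}$$
We use three strips, with displacements vanishing near the edges of each.

*The strip $0<s<1$.* Start with the pleat $y=c^2mY(s)$. Put $B=2c^2m^2Y$ and $\psi=t+cs$. Then
$$Q_{m\,dt^2}(y,0)=y'^2ds^2-B\,dt^2,$$
$$H':=m\,dt^2+\nabla^2y=m\,d\psi^2-2mc\,ds\,d\psi+mc^2(1+Y'')\,ds^2 .$$
Thus the level lines of $\psi$ are asymptotic for $H'$ wherever $Y''=-1$.

Put $\zeta=cmZ$. Let $P,U,V$ be the functions of $(s,\theta)$ with zero $\theta$-mean such that
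$$2P_\theta=B-\zeta_\theta^2,\qquad U_\theta=m\zeta,\qquad V_\theta=-P_s-\zeta_s\zeta_\theta-2mc\zeta .$$
The right sides have zero mean, by Lemma 2 and the oddness of $\zeta$. Evaluating at $\theta=N\psi$, set
$$z=N^{-1}\zeta,\qquad W=N^{-1}P\,d\psi+N^{-2}(U\,d\psi+V\,ds).$$
Expansion gives $Q_{H'}(z,W)=B\,d\psi^2+E$, where
$$E=-\frac{2m^2c^3}{N}Z(1+Y'')\,ds^2+\frac1{N^2}\Big((\zeta_s^2+2V_s)\,ds^2+2U_s\,ds\,d\psi\Big).\tag{8}$$
By (1), the superposition of $(y,0)$ and $(z,W)$ satisfies
$$Q_{m\,dt^2}=(y'^2+c^2B)\,ds^2+2cB\,ds\,dt+E .\tag{9}$$
The coefficient $y'^2+c^2B$ has integral $c^4m^2J$. Also
$$\nabla^2(y+z)=Ncm\,Z_{\theta\theta}\,d\psi^2+O(1).\tag{10}$$

*The strip $1<s<2$.* Use the translated construction with $-c$ in place of $c$. This reverses the sign of the term $2cB\,ds\,dt$ in (9).

*The strip $2<s<3$.* Let $Z_0(s)$ be a fixed bump function in this interval times $\sin(ns)$, normalized by $\int Z_0'^2=1$. For large $n$ and $j\le4$ we have $|Z_0^{(j)}|\le C_1n^{j-1}$, with $C_1$ absolute. Take $n=\Gamma N/(3C_1)$ and use the pair $(aZ_0,0)$. It gives
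$$Q_{m\,dt^2}=a^2Z_0'^2\,ds^2+E,\qquad E=-2maZ_0\,dt^2 .$$
By (7), the bounds (5) hold on this strip if $m_0=\gamma/(18C_1^2)$.

Fix this $m_0$. By (7) and Lemma 2, the coefficient of $N$ in (10) is bounded *independently of $\tau$*. Let $\Gamma$ exceed that bound by $1$. Then choose $\tau$ so small that the first term of (8) is at most $\gamma/(2\Gamma N)$. For large $N$, the bounds (5) and (6) now hold on all three strips.

Extend periodically in $s$. We have obtained
$$Q_{m\,dt^2}=p(s)\,ds^2+q(s)\,ds\,dt+E,$$
where $q$ has mean zero and, by (7), $p$ has mean $b$. Finally add to $w$ the periodic form
$$\tfrac12\Big(\int_0^s(b-p)\Big)ds-\tfrac12\Big(\int_0^sq\Big)dt .$$
This replaces $p$ by $b$ and $q$ by $0$. ∎

## 4. The model stage

**Proposition 4.** *Let $\mathcal B$ be a bounded family of pairs $(H,D)$ with $|D-I|\le r_0/2$, and let $\eta\in(0,1)$. There are $K\ge1$ and a bounded family $\mathcal B'$ such that each $(H,D)\in\mathcal B$ admits $(\varphi,w)\in\mathcal B'$ with*
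$$|\varphi|\le\eta,\qquad|\nabla^2\varphi|\le K,\qquad|Q_H(\varphi,w)-D|\le\eta/K .$$

*Proof.* All choices below are uniform over $\mathcal B$.

*Step 1: reduction to rank one.* Apply Lemma 1 with $\rho=1$, $i=1$ and $\varepsilon$ sufficiently small. We get a bounded family of $(\varphi_0,w_0,b)$ with
$$Q_H(\varphi_0,w_0)=D-b\,dx_1^2,\qquad|\varphi_0|\le\eta/2 .$$
Put $H^0=H+\nabla^2\varphi_0$, and let $M\ge1$ bound $|H^0|$ and $|\nabla^2\varphi_0|$.

*Step 2: anisotropic scaling.* For $\lambda\ge M$ let $(s,t)=\Psi(x)=(\lambda x_1,\lambda^{1/2}x_2)$. Then
$$Q_{H^0}(\lambda^{-1}\Psi^*\tilde\varphi,\lambda^{-2}\Psi^*\tilde w)=\lambda^{-2}\Psi^*Q_{\tilde H}(\tilde\varphi,\tilde w),\tag{11}$$
where, with coefficients evaluated at $\Psi^{-1}(s,t)$,
$$\tilde H=\lambda^{-1}H^0_{11}\,ds^2+2\lambda^{-1/2}H^0_{12}\,ds\,dt+H^0_{22}\,dt^2 .$$

Set $C'=2+2C_0/r_0$ and $\gamma=\eta r_0/C'$. Take $\Gamma$ from Lemma 3, and put
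$$K_1=\Gamma N,\qquad\rho=\frac{2\gamma}{r_0K_1},\qquad\varepsilon=\frac{r_0\rho^{1/2}}{2K_1}.$$
As $N\to\infty$ we have $\varepsilon N\to0$. By (5) and (6), we can fix $N$ so that $\rho\le\frac14$ and, for all parameter values,
$$\|E\|_\varepsilon\le\tfrac32\gamma/K_1,\qquad\|m\,dt^2+\nabla^2\varphi\|_\varepsilon\le\tfrac32K_1 .$$

Substitute the functions $(b-\rho,H^0_{22})\circ\Psi^{-1}$ for the parameters in Lemma 3, and call the resulting pair $(\varphi_1,w_1)$. Every derivative of these parameter functions is $O(\lambda^{-1/2})$. So are the first two coefficients of $\tilde H$, with all their derivatives. Hence, for large $\lambda$, the error $E_1=Q_{\tilde H}(\varphi_1,w_1)-(b-\rho)\,ds^2$ satisfies
$$\|E_1\|_\varepsilon\le2\gamma/K_1=r_0\rho,$$
and
$$\|\tilde H+\nabla^2\varphi_1\|_\varepsilon\le2K_1=r_0\rho^{1/2}/\varepsilon,\qquad|\nabla^2\varphi_1|\le\tfrac32K_1 .$$

*Step 3: moving the error into the slow direction.* Apply Lemma 1 with $i=2$ to the data $(\tilde H+\nabla^2\varphi_1,\ \rho I-E_1)$, and superpose the result on $(\varphi_1,w_1)$. We obtain $(\tilde\varphi,\tilde w)$ with
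$$Q_{\tilde H}(\tilde\varphi,\tilde w)=b\,ds^2+\rho(1-b')\,dt^2,\qquad|1-b'|\le\tfrac12,\qquad|\nabla^2\tilde\varphi|\le(C'-\tfrac12)K_1 .$$
Moreover $|\tilde\varphi|$ is bounded independently of $\lambda$.

Pull this pair back by (11) and superpose it on $(\varphi_0,w_0)$. Note that $\lambda^{-2}\Psi^*ds^2=dx_1^2$ and $\lambda^{-2}\Psi^*dt^2=\lambda^{-1}dx_2^2$. For a fixed large $\lambda$, the resulting pair satisfies $|\varphi|\le\eta$ and
$$|\nabla^2\varphi|\le M+(C'-\tfrac12)\lambda K_1\le C'\lambda K_1=:K,\qquad|Q_H(\varphi,w)-D|\le\frac\rho{2\lambda}=\frac\eta K .$$
With the constants fixed, each operation above preserves bounded families. ∎

## 5. A local stage for immersions

We use the standard commutator estimate [6]. If a bar denotes convolution with a fixed radial mollifier at scale $l$, then
$$|\nabla^j(\overline{f_1f_2}-\bar f_1\bar f_2)|\le C_j\,l^{2-j}\sup|\nabla f_1|\,\sup|\nabla f_2|,\tag{12}$$
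with suprema over the $l$-ball about the point. The next lemma allows us to localize the mollification.

**Lemma 5.** *If $u$ is $C^2$ on $B=B(x,\ell)$ and $l<\ell$, then*
$$|\partial_iu(x)\cdot(\bar u-u)(x)|\le C\ell\Big(\operatorname{osc}_Bdu^2+\ell^2\sup_B|\nabla^2u|^2\Big).$$

*Proof.* Let $k$ be the mollified fundamental solution of the Laplacian minus the fundamental solution itself. By radial symmetry, $k$ is supported in the closed $l$-ball and $\|\nabla k\|_{L^1}\le C\ell$. Also $\int\nabla k=0$. For $f_i=\partial_iu(x)\cdot u$ we have, at $x$,
$$\bar f_i-f_i=k*\Delta f_i=\sum_j\Big(\partial_jk*(Sf)_{ij}-\tfrac12\partial_ik*(Sf)_{jj}\Big).$$
This is at most $C\ell\operatorname{osc}_BSf$ in absolute value. Finally, $Sf=du(x)^2+du^2-(du-du(x))^2$. ∎

For a positive function $\delta$, define the *relative error*
$$e(u,\delta)=\delta^{-1}|g-du^2-\delta g|_g ,$$
where $|\cdot|_g$ is the operator norm with respect to $g$.

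**Proposition 6.** *There are absolute constants $r,h_*\in(0,1)$, $\sigma\ge8$, $R\ge\sigma$ and $C_*$ with the following property. Let $\ell>0$ and $0<h\le h_*$, and put*
$$\Lambda=\tfrac12\sigma^{3/2},\qquad h'=h/\sigma,\qquad\ell'=\ell/\Lambda .$$
*Let $X\subset\mathbb R^2$ be compact, and let $X_j$ be its closed $jR\ell$-neighbourhood. Suppose that $g\in C^0$, $\delta\in C^1$ and $u\in C^2$ are defined near $X_4$, and that on $X_4$*
$$|g-I|\le r,\qquad|g(x)-g(y)|\le h/R\ \text{ for }|x-y|\le\ell,$$
$$2h'\le\delta\le4h,\qquad|\nabla\delta|\le\frac\delta{10R\ell},\qquad|\nabla^2u|\le\frac{\delta^{1/2}}\ell,\qquad e(u,\delta)\le10r .$$
*Then there are $u'\in C^2$ and $\delta'\in C^1$, equal to $u$ and $\delta$ outside $X_3$, such that the following hold on $X_3$.*

*(a) $h'\le\delta'\le\delta$, and $\delta'=h'$ on $X$.*

*(b) $e(u',\delta')\le e^*+r$, where $e^*(x)=\sup_{B(x,\ell)}e(u,\delta)$. On $X$, $e(u',\delta')\le r$.*

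*(c) $|\nabla^2u'|\le h'^{1/2}/\ell'$ and $|\nabla\delta'|\le h'/(10R\ell')$.*

*(d) $|u'-u|+\ell|\nabla(u'-u)|\le C_*\ell h^{1/2}$.*

*Proof.* We choose the constants in the order $r,\beta,\eta,K,\sigma$, and finally $R$ and $h_*$. Constants written $C$ are independent of all of them. The notation $o(1)$ refers to the limit $R\to\infty$, $h_*\to0$ with the earlier constants fixed, uniformly in the data. In particular $o(\delta)=o(h')$. On every $\ell$-ball centred in $X_3$, the oscillations of $\delta$ and $g$ are $o(\delta)$.

Take cutoffs $\chi,\chi_1$ with values in $[0,1]$ and $j$-th derivatives at most $C_j(R\ell)^{-j}$. We require $\chi=1$ on $X$ with support in $X_1$, and $\chi_1=1$ on $X_2$ with support in $X_3$.

*Step 1: smoothing.* Mollify at scale $\beta\ell$, where $\beta\le\frac12$. Put $G=g-du^2$ and $G_1=\bar g-d\bar u^2$. On $X_3$,
$$|\bar u-u|+\ell|\nabla(\bar u-u)|\le C\beta\ell\delta^{1/2},\qquad|\nabla^2\bar u|\le C\delta^{1/2}/\ell .$$
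Since $G_1=\bar G+(\overline{du^2}-d\bar u^2)$, estimate (12) and the usual convolution bounds give
$$|G_1-\delta g|_g\le(e^*+C\beta^2+o(1))\,\delta,\tag{13}$$
$$\ell^j|\nabla^jG_1|\le C_{j,\beta}\,\delta,\qquad\ell^{j+1}|\nabla^{j+2}\bar u|\le C_{j,\beta}\,\delta^{1/2}.\tag{14}$$

Set $u_1=u+\chi_1(\bar u-u)$, so that $|\nabla^2u_1|\le C\delta^{1/2}/\ell$. Lemma 5 gives $|\partial_iu\cdot(\bar u-u)|\le C\ell\delta$. Hence all terms of $du_1^2$ that contain $d\chi_1$ are $o(\delta)$, and
$$g-du_1^2=(1-\chi_1)G+\chi_1G_1+\chi_1(1-\chi_1)(du-d\bar u)^2+o(\delta).$$
Therefore
$$e(u_1,\delta)\le e^*+C\beta^2+o(1).\tag{15}$$
Choose $\beta$ so that $C\beta^2\le r/4$ in (13) and (15).

*Step 2: the model data.* For small $r$ and $h_*$ we have $|d\bar u^2-I|\le\frac12$. Let $\nu$ be the unit normal of $\bar u$, and put
$$\mathrm{II}=\nu\cdot\nabla^2\bar u,\qquad T=\nabla\bar u\,(\nabla\bar u^T\nabla\bar u)^{-1},\qquad a=(\bar\delta-h')^{1/2}.$$
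Then $a^2=\delta-h'+o(\delta)$ lies in $[\delta/3,2\delta]$, and $\ell^j|\nabla^ja|\le C_{j,\beta}\,a/R$ for $j\ge1$. Define fields on $\mathbb R^2$ by
$$H(x/\ell)=\chi_1\frac{\ell\,\mathrm{II}}a,\qquad D(x/\ell)=I+\chi_1\Big(\frac{G_1-h'\bar g}{a^2}-I\Big).$$
We have $|H|\le C$, and (13) gives $|D-I|\le Cr$ once the $o(1)$ terms are below $r$. Fix $r$ so that $Cr\le r_0/2$.

By (14) and $h'\le\delta/2$, the pairs $(H,D)$ lie in a bounded family that depends *only on $\beta$*. Proposition 4 provides $K=K(\beta,\eta)$ and $(\varphi,w)$.

*Step 3: the perturbation.* Set
$$f=\ell\chi a\,\varphi(x/\ell),\qquad\omega=\ell\chi^2a^2\,w(x/\ell),$$
$$u'=u_1+f\nu+T\omega,\qquad\delta'=(1-\chi^2)\delta+\chi^2h' .$$
Property (a) is immediate. With implied constants depending only on $\beta$ and $\eta$,
$$\ell^{j-1}|\nabla^jf|=O(\delta^{1/2}),\qquad\ell^{j-1}|\nabla^j\omega|=O(\delta)\qquad(j=0,1,2),$$
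$$\ell^j(|\nabla^j\nu|+|\nabla^jT|)=O(\delta^{1/2})\qquad(j=1,2).\tag{16}$$
These bounds give (d). They also give
$$|\nabla^2u'|\le|\nabla^2u_1|+\frac{aK}\ell+o\Big(\frac{\delta^{1/2}}\ell\Big)\le\frac{C_2Kh^{1/2}}\ell,\qquad|\nabla\delta'|\le\frac{C_3h}{R\ell},$$
with $C_2,C_3$ absolute. Enlarge $C_2$ so that $2C_2\ge\max\{8,(20C_3)^2\}$, and put
$$\sigma=2C_2K .$$
Since $h'^{1/2}/\ell'=\sigma h^{1/2}/(2\ell)$ and $h'/\ell'=\sigma^{1/2}h/(2\ell)$, property (c) follows.

*Step 4: the new error.* Outside $X_1$, property (b) follows from (15). Near $X_1$ we have $u_1=\bar u$. We use the identities
$$\partial_i\bar u\cdot\partial_j\nu=-\mathrm{II}_{ij},\qquad\partial_i\bar u\cdot\partial_j(T\omega)=\partial_j\omega_i-\partial_{ij}\bar u\cdot T\omega .$$
Together with (16), they give $du'^2-d\bar u^2=Q_{\mathrm{II}}(f,\omega)+O(\delta^{3/2})$. The terms in which a derivative falls on $\chi a$ are $O(\delta/R)$. Thus, evaluating the model fields at $x/\ell$,
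$$du'^2-d\bar u^2=\chi^2a^2Q_H(\varphi,w)-2\chi(1-\chi)a^2\varphi H+o(\delta).$$
Since $a^2D=G_1-h'\bar g$ here, we obtain
$$\begin{aligned}g-du'^2-\delta'g={}&(1-\chi^2)(G_1-\delta g)+2\chi(1-\chi)a^2\varphi H\\&-\chi^2a^2\big(Q_H(\varphi,w)-D\big)+o(\delta).\end{aligned}$$
Now $\chi(1-\chi)\le1-\chi^2$ and $a^2/K\le8h/K=16C_2h'$. By (13) and Proposition 4,
$$|g-du'^2-\delta'g|_g\le(1-\chi^2)\,\delta\,\big(e^*+\tfrac r4+C\eta\big)+C\eta\,\chi^2h'+o(h').$$
Choose $\eta$ with $C\eta\le r/4$. This fixes $K$ and $\sigma$. Finally take $R$ large and $h_*$ small, which proves (b). ∎

## 6. Proof of Theorem A

Define $\alpha$ by $\Lambda^{2\alpha}=\sigma$, and put $p=1/(2\alpha)$. Since $\sigma<\Lambda<\sigma^{3/2}$,
$$\frac13<\alpha=\frac1{3-2\log2/\log\sigma}<\frac12 .$$

**Preparation.** Multiplying the given map by a constant slightly less than $1$, we may assume it is strictly short. If $\partial\Sigma\ne\emptyset$, extend the metric and the map to a slightly larger compact surface $\Sigma'$, keeping the hypotheses. Otherwise put $\Sigma'=\Sigma$.

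Fix a small $h_0\le h_*$. Apply the Nash–Kuiper theorem to a smooth metric sufficiently close to $(1-h_0)g$, and approximate the result in $C^1$ by a smooth map. We obtain a smooth immersion $u^0$, as uniformly close to the given map as we like, with
$$e(u^0,h_0)\le r,\qquad(du^0)^2\ge g/2 .$$
It is an embedding if the given map is.

We cover $\Sigma$ by three charts in the interior of $\Sigma'$, possibly disconnected, in each of which $|g-I|\le r$. To do this, take a fine triangulation. In its barycentric subdivision, the open stars of the barycentres of the simplices of a fixed dimension are pairwise disjoint. Choose coordinates with $|g-I|\le r$ on each star that meets $\Sigma$, and translate their images apart. Finally choose a compact subset of each of the three charts so that these subsets still cover $\Sigma$.

We use a variant of the adapted short immersions of [5]. Call a pair $u\in C^{1,\alpha}(\Sigma';\mathbb R^3)$, $\delta\in C^0(\Sigma';[0,h_0])$ *$q$-adapted* if the following two conditions hold.

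- Everywhere, $|g-du^2-\delta g|_g\le q\delta$.
- On $\{\delta>0\}$ we have $u\in C^2$ and $\delta\in C^1$, and for some constant $A$,
$$|\nabla^2u|\le A\delta^{1/2-p},\qquad|\nabla\delta|\le A\delta^{1-p}.\tag{17}$$

Derivatives are taken with respect to any smooth background metric; the choice affects only $A$. The pair $(u^0,h_0)$ is $r$-adapted. We set $e(u,\delta)=0$ where $\delta=0$.

**Lemma 7.** *Let $(u,\delta)$ be $q$-adapted with $q\le9r$, and let $L$ be a compact subset of one of the charts. There is a $(q+2r)$-adapted pair $(\hat u,\hat\delta)$ with*
$$\hat\delta\le\delta,\qquad\hat\delta=0\text{ on }L,\qquad|d\hat u-du|_g\le CC_*h_0^{1/2},$$
*and with $\sup|\hat u-u|$ as small as we like.*

*Proof.* Work in the chart. For a small $\ell_0>0$, put $h_k=h_0\sigma^{-k}$ and $\ell_k=\ell_0\Lambda^{-k}$. Let $\Omega_k$ be the closed $8R\ell_k$-neighbourhood of $L$. Note that
$$\ell_k=\ell_0(h_k/h_0)^p.\tag{18}$$
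Take $\ell_0$ so small that $\Omega_0$ lies in the chart. Since $g\in C^{0,2\alpha}$, we may also assume that the hypotheses on $g$ in Proposition 6 hold on $\Omega_0$ for every $(h_k,\ell_k)$. By (17) and (18), we may further assume that, for every $k$,
$$|\nabla^2u|\le\frac{\delta^{1/2}}{\ell_k},\qquad|\nabla\delta|\le\frac\delta{10R\ell_k}\qquad\text{on }\Omega_k\cap\{\delta>h_{k+1}\}.\tag{19}$$

Start from $(u_0,\delta_0)=(u,\delta)$. We obtain $(u_{k+1},\delta_{k+1})$ by applying Proposition 6, with $h=h_k$ and $\ell=\ell_k$, to the set
$$X^k=\Omega_{k+1}\cap\{\delta_k\ge4h_{k+1}\}.$$
If this set is empty, we change nothing. Write $T_k=(X^k)_3$ for the compact set outside which nothing is changed. Put $T_{-1}=\emptyset$ and $e_k=e(u_k,\delta_k)$. We prove the following statements by induction.

1. On $\Omega_k$, $\delta_k\le4h_k$.
2. On $T_{k-1}$, we have $h_k\le\delta_k\le4\sigma h_k$, $|\nabla^2u_k|\le h_k^{1/2}/\ell_k$ and $|\nabla\delta_k|\le h_k/(10R\ell_k)$.
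3. The set $\Omega_k\setminus T_{k-1}$ meets no $T_j$ with $j<k$. Hence $(u_k,\delta_k)=(u,\delta)$ near its points.
4. On $\Omega_k$, $e_k\le q+r$. Everywhere, $e_k\le q+2r$.

They hold for $k=0$. Assume them for $k$. By statements 2 and 3, the bounds (19) hold for $(u_k,\delta_k)$. Also $(X^k)_4\subset\Omega_k$, because $\Lambda\ge2$. Integrating the bound for $\nabla\log\delta_k$ along segments starting in $X^k$ gives
$$\delta_k\ge4\exp(-2/5)\,h_{k+1}>2h_{k+1}\quad\text{on }(X^k)_4 .$$
So Proposition 6 applies.

Statements 1 and 2 for $k+1$ follow from (a), (c) and the definition of $X^k$. On $T_{k-1}$ we have $\delta_k\ge h_k\ge4h_{k+1}$, so $\Omega_{k+1}\cap T_{k-1}\subset X^k\subset T_k$. This gives statement 3.

The bound $e_{k+1}\le q+2r$ follows from (b). The bound $e_{k+1}\le q+r$ on $\Omega_{k+1}$ is clear on $X^k$ and outside $T_k$. At any other point $x\in\Omega_{k+1}$ we have $\delta_k(x)<4h_{k+1}$, and hence $\delta_k<8h_{k+1}\le h_k$ on $B(x,\ell_k)$. This ball therefore lies in $\Omega_k\setminus T_{k-1}$, where $e_k\le q$. Now (b) gives $e_{k+1}(x)\le q+r$, which completes the induction.

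Put $v_k=u_{k+1}-u_k$. By (c), (d), (18) and (19), there is a constant $A'$ independent of $k$ such that
$$|\nabla v_k(x)-\nabla v_k(y)|\le A'\min\{\ell_k^\alpha,\ \ell_k^{\alpha-1}|x-y|\}.$$
Summing separately over $\ell_k\le|x-y|$ and $\ell_k>|x-y|$ shows that the $C^1$ limit $\hat u$ of the $u_k$ belongs to $C^{1,\alpha}$. The bounds on $\hat u-u$ follow from (d), since $\ell_0$ can be arbitrarily small.

The functions $\delta_k$ decrease uniformly to a continuous function $\hat\delta$, which vanishes on $L$ by statement 1. The error bound in statement 4 passes to the limit. Off $L$, both sequences are locally eventually constant. At a point lying in no $T_k$, the bounds (17) are inherited from $(u,\delta)$. At any other point off $L$, let $T_{k-1}$ be the last of these sets containing it. Then statement 2 and (18) give (17), with a constant independent of $k$. ∎

**Conclusion.** Apply Lemma 7 successively to the three compact sets, starting from $(u^0,h_0)$. The final pair $(\hat u,\hat\delta)$ has $\hat\delta=0$ on $\Sigma$. Hence $\hat u$ is a $C^{1,\alpha}$ isometric immersion of $\Sigma$, as uniformly close to $u^0$ as we like.

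Suppose that $u^0$ is an embedding. We may have chosen $h_0$ so small that $|d\hat u-du^0|_g\le\frac14$. Let $d_g$ be the length distance on $\Sigma'$. Since $(du^0)^2\ge g/2$, there is $d_0>0$, depending only on $u^0$ and $g$, such that
$$|u^0(x)-u^0(y)|\ge\tfrac12d_g(x,y)\quad\text{whenever }d_g(x,y)\le d_0 .$$
For such pairs, $|\hat u(x)-\hat u(y)|\ge\frac14d_g(x,y)$. For all other pairs, $|u^0(x)-u^0(y)|$ has a positive lower bound. Taking $\sup|\hat u-u^0|$ smaller than half that bound makes $\hat u$ injective. ∎

## 7. Proof of Theorem B

It suffices to approximate a function $v_0\in C_c^\infty(\mathbb R^2)$. Cutting off the Newtonian potential of $f$ gives $\Phi\in C_c^1(\mathbb R^2)$ with $\Delta\Phi=f$ in $\Omega$. Put $A=(h_0-2\Phi)I$, so that $-\frac12\operatorname{curl}\operatorname{curl}A=f$ in $\Omega$.

With a new constant $\sigma\ge8/r_0$, define $\Lambda,h_k,\ell_k$ as before. We construct smooth pairs $(v_k,w_k)$ with
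$$|A-Q_0(v_k,w_k)-h_kI|\le r_0h_k/8,\qquad|\nabla^2v_k|\le h_k^{1/2}/\ell_k.\tag{20}$$
These bounds hold for $k=0$ with $w_0=0$, if $h_0$ is large and $\ell_0$ is small.

Given (20), mollify at scale $\beta\ell_k$ and set
$$H(x/\ell_k)=\ell_kh_k^{-1/2}\nabla^2\bar v_k,\qquad D(x/\ell_k)=h_k^{-1}\big(\bar A-Q_0(\bar v_k,\bar w_k)-h_{k+1}I\big).$$
By (12), for a small absolute $\beta$ we have $|D-I|\le r_0/8+C\beta^2+1/\sigma\le r_0/2$. The pairs $(H,D)$ lie in a bounded family depending only on $\beta$. Apply Proposition 4 with $\eta=r_0^2/128$, and put $\sigma=8K/r_0$.

Let $(v_{k+1},w_{k+1})$ be the superposition of $(\bar v_k,\bar w_k)$ and $\big(\ell_kh_k^{1/2}\varphi(x/\ell_k),\ \ell_kh_kw(x/\ell_k)\big)$. By (1), the new error is at most
$$\eta h_k/K+\ell_k\sup|\nabla A|=r_0h_{k+1}/16+\ell_k\sup|\nabla A| .$$
Since $\Lambda>\sigma$, this is at most $r_0h_{k+1}/8$ for every $k$ if $\ell_0$ is small. Also
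$$|\nabla^2v_{k+1}|\le2Kh_k^{1/2}/\ell_k\le h_{k+1}^{1/2}/\ell_{k+1}.$$
This proves (20) for $k+1$.

For $j=0,1,2$ we have $|\nabla^j(v_{k+1}-v_k)|\le Ch_k^{1/2}\ell_k^{1-j}$. As in Lemma 7, the $v_k$ converge in $C^1$ to some $v\in C^{1,\alpha'}$, where $\Lambda^{2\alpha'}=\sigma$ and hence $\alpha'>1/3$. Moreover $\sup|v-v_0|\le Ch_0^{1/2}\ell_0$, which is arbitrarily small. Finally $\operatorname{curl}\operatorname{curl}Sw_k=0$, so (20) yields the equation in the limit. ∎
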